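# The groups elementarily equivalent to a free group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group of any cardinality is elementarily equivalent to a non-abelian free group if and only if it satisfies the ∀∃ theory of free groups and no centralizer of a non-trivial element is $p$-divisible for a prime $p$. In particular, a non-abelian locally free group is elementarily free exactly when it contains no $\mathbb Z[1/p]$. We also characterize the elementary subgroups of all elementarily free groups.

## 1. Introduction

Let $F=F_2$. A group is *elementarily free* if it has the same first-order theory as $F$.

Kharlampovich–Myasnikov [KM] and Sela [S6] solved Tarski's problem and showed that the finitely generated elementarily free groups are the non-abelian hyperbolic towers. See [GLS] for the corrected definition. Perin [Pe] described their elementary subgroups.

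For infinitely generated groups, several families of examples are known: Fraïssé limits [KMS, GLS], free products such as $\mathbb Z*(\mathbb Z\oplus\mathbb Q)$ [KN1], and nonstandard free groups [MN]. The best general result is a necessary condition due to Kharlampovich and Natoli [KN2]: a countable elementarily free group whose abelian subgroups are cyclic is the union of a chain of hyperbolic towers. The inclusions in such a chain need not be elementary, and to our knowledge the converse was open even for chains of free groups.

We give a necessary and sufficient condition for all groups.

**Theorem A.** *A group is elementarily free if and only if*

1. *it satisfies every ∀∃ sentence true in $F$, and*
2. *no centralizer of a non-trivial element is $p$-divisible for any prime $p$.*

Condition 1 passes to directed unions, so we obtain the following.

**Corollary.** *A directed union of elementarily free groups, along arbitrary inclusions, is elementarily free if and only if it satisfies condition 2. A non-abelian locally free group is elementarily free if and only if it contains no $\mathbb Z[1/p]$.*

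For example, the perfect locally free group $\langle t_1,t_2,\dots\mid t_n=[t_{n+1},t_{n+2}]\rangle$ has cyclic centralizers and is therefore elementarily free. This answers a question of Bogopolski [Bo].

Closed subgroups and towers are defined algebraically in §§2–3.

**Theorem B.** *Let $G$ be elementarily free and let $A\le G$ be non-abelian. The following are equivalent:*

1. *$A$ is an elementary subgroup;*
2. *every ∀∃ formula over $A$ that holds in $A$ holds in $G$;*
3. *$A$ is closed in $G$.*

*They imply that every finite subset of $G*F_\omega$ lies in a subgroup that is a tower over $A$. If $G$ contains no $\mathbb Z^2$, the converse holds too.*

**Theorem C.** *A group containing no $\mathbb Z^2$ is elementarily free if and only if it contains no $\mathbb Z[1/p]$ and is a directed union of finitely generated elementarily free groups.*

Theorem C contains the theorem of [KN2] and its converse. For groups containing $\mathbb Z^2$, our criterion is Theorem A, and we prove only the necessity of the tower condition.

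The proof has two main ingredients: a reduction theorem (§6) and a uniform bound for chains of free groups (§7). Several tools adapt earlier ideas. Variants are modelled on Sela's families of solutions [S3] and Perin's preretractions. Proposition 3.6 is a theorem of Merzlyakov type. Section 6 uses Robinson forcing and Scott's complexity [Sc]. The symmetry argument in §7 is inspired by Dyer and Scott [DS]. We use a theorem of Sklinos that rests on Sela's work, so this is not an independent solution of Tarski's problem.

## 2. Preliminaries

### Logic and groups

Let $\mathsf T_0$ be the ∀∃ theory of $F$, and let $\mathsf T$ be the theory described in Theorem A. Write $A\prec_1B$ if $A$ is existentially closed in $B$. Write $A\prec_2B$ if every ∀∃ formula over $A$ true in $A$ is true in $B$. A star denotes an ultrapower and $\prod$ an ultraproduct. We use these standard facts.

- ∀∃ formulas pass to existentially closed subgroups and to directed unions.
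- $A\prec_1B$ if and only if $B$ embeds over $A$ in some $A^*$. The image can be taken existentially closed if and only if $A\prec_2B$.
- $G\models\mathsf T_0$ if and only if $G\prec_1F^*$ for some ultrapower.

In a model of $\mathsf T_0$, the centralizer $Z$ of a non-trivial element has $[Z:Z^p]\le p$, so $Z\prec_1\mathbb Z^*$ for some ultrapower. In a model of $\mathsf T$ we have $Z\equiv\mathbb Z$.

Except for some finite extensions in §7, all our groups embed in ultrapowers of $F$. This class is closed under free products. Its members are torsion-free, have malnormal maximal abelian subgroups, and are linear, hence equationally Noetherian. Their finitely generated subgroups are limit groups, which are finitely presented [S1].

A family of homomorphisms *discriminates* a group if every finite set of non-trivial elements survives under one of them. If $G$ is non-abelian and $L$ is a limit group, the retractions onto $G$ discriminate $G*L$.

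### Trees and variants

An action on a tree is *admissible* if its edge groups are non-trivial and the tree is bipartite as follows. *Abelian* vertices have distinct maximal abelian subgroups as stabilizers. The other vertices have non-abelian stabilizers and are labelled *rigid* or *surface*. A surface vertex has group $\pi_1\Sigma$, where $\Sigma$ is compact and not a pair of pants, and its edges correspond bijectively to the maximal boundary subgroups. In an admissible tree, the fixed set of a non-trivial element has diameter at most 2.

An *indecomposable pair* $(E,A_0)$ consists of a non-abelian limit group $E$ and a finitely generated subgroup $A_0$, trivial or non-abelian, relative to which $E$ is freely indecomposable. A *JSJ tree* for the pair is an admissible tree with two properties. If $A_0\ne1$, it fixes a rigid vertex. The rigid vertex groups and edge groups are elliptic in every abelian splitting relative to $A_0$ and to the non-cyclic abelian subgroups.

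The twice-punctured projective plane and the once-punctured Klein bottle are *exceptional*. The *fixed subgroups* of an admissible tree are:

- the rigid vertex groups and edge groups;
- the groups of twice-punctured projective planes;
- in each once-punctured Klein bottle, the pair of pants obtained by cutting along the non-separating two-sided curve.

A homomorphism $h:E\to G$ is *non-degenerate* if surface groups have non-abelian image and edge groups have non-trivial image. For non-degenerate $h,h'$ and $m\ge1$, write $h\sim_mh'$ *in $G$* if:

- they agree on $A_0$;
- they agree up to conjugation in $G$ on each fixed subgroup;
- for each abelian vertex group $Z$ there is $g\in G$ with $h'(z)^g\in h(z)\,C_G(hZ)^m$ for all $z\in Z$.

This is an existentially definable equivalence relation. If $E\le G$, an *$m$-variant* of $E$ is a homomorphism equivalent to the inclusion.

The modular group of $(E,A_0)$ is generated by the Dehn twists of abelian splittings relative to $A_0$. It has a finite-index subgroup $\mathrm{Mod}_m$ such that $h\alpha\sim_mh$ for all non-degenerate $h$ and all $\alpha\in\mathrm{Mod}_m$.

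### Towers

A *floor* over a non-abelian group $G$ is one of the following:

- $G*\mathbb Z$;
- $G*_Z(Z\times\mathbb Z)$, with $Z$ maximal abelian in $G$;
- a group $G\cup\Sigma$ obtained by attaching a compact connected surface along its non-empty boundary to non-trivial loops of $G$. Here $\Sigma$ is a punctured torus or has $\chi\le-2$, and there must be a retraction $r$ onto $G$ with $r(\pi_1\Sigma)$ non-abelian.

A *tower* over $G$ is obtained by finitely many floors. For a surface floor, $\Gamma$ denotes the group of automorphisms over $G$ generated by Dehn twists in $\Sigma$, including boundary twists.

### Quoted results

**(F1) JSJ decompositions** [GL, Theorem 9.5]. An indecomposable pair has a minimal JSJ tree, invariant under the automorphisms preserving $A_0$, unless $A_0=1$ and $E$ is a closed surface group. Its rigid vertex groups and edge groups are elliptic in all abelian splittings relative to $A_0$.

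**(F2) Shortening** [RS, S1, Gu, JS]. Let $E$ be a non-cyclic limit group, freely indecomposable relative to a finite family $\mathcal H$ of finitely generated subgroups. Let $h_n$ map $E$ to torsion-free groups acting on simplicial trees with trivial edge stabilizers. For finitely generated $X\le E$, let $\ell(h_n,X)$ be the least total displacement of a point by the images of fixed generators. Take limits along an ultrafilter, and call $(h_n)$ *stably injective* if each non-trivial element almost always survives.

(a) Let $\Delta$ have finite index in the modular group relative to $\mathcal H$. If $(h_n\alpha_n)$ is stably injective for all choices $\alpha_n\in\Delta$, then some choice satisfies
$$\ell(h_n\alpha_n,E)=O\Big(1+\sum_{H\in\mathcal H}\ell(h_n,H)\Big).$$

(b) Suppose $\mathcal H=\emptyset$, the targets act freely, and $(h_n)$ is stably injective. Then $\ell(h_n,X)=o(\ell(h_n,E))$ for every rigid vertex group or edge group $X$ of the JSJ tree.

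**(F3) Strict maps** ([S1, Proposition 5.10], [BF]; see also the appendix of [GLS]). Variants and floor retractions are strict in Sela's sense, with exceptional surfaces replaced by their fixed subgroups. Hence, for a variant $f$, the maps $f\alpha$ with $\alpha\in\mathrm{Mod}_m$ discriminate $E$. The maps $r\gamma$ with $\gamma\in\Gamma$ discriminate a surface floor. An abelian floor is discriminated by sending its new generator to powers of any fixed non-trivial element of $Z$.

**(F4) Surfaces** ([Pe, §3], [GLS]). A non-cyclic finitely generated subgroup of infinite index in the group of a surface with boundary splits freely relative to its peripheral subgroups.

Next, let $\Sigma$ be a surface vertex of an admissible $K$-tree, and collapse all edges not adjacent to its orbit. Let $p:\pi_1\Sigma\to K$ be a conjugation on each boundary subgroup, but not an isomorphism onto a conjugate of $\pi_1\Sigma$. Pinch a maximal system of disjoint essential two-sided curves killed by $p$. Then each resulting surface maps into the stabilizer of a non-surface vertex.

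**(F5) Uniform finiteness** [Sk]. In a definable family of equivalence relations over $F$, the number of classes is uniformly bounded whenever it is finite.

### Two lemmas on variants

**Lemma 2.1.** *Let $T$ be a JSJ tree of $(E,A_0)$. Let $E\le E'$, and let $T'$ be an admissible $E'$-tree in which $A_0$, if non-trivial, fixes a rigid vertex.*

*(a) Rigid vertex groups of $T$ lie in rigid vertex groups of $T'$. Edge groups of $T$ lie in rigid vertex groups or edge groups of $T'$.*

*(b) An $m$-variant with respect to $T'$ restricts to an $m$-variant of $E$.*

*Proof.* A non-peripheral element of a surface group of $T'$ is hyperbolic in some refinement of $T'$ along a curve. Thus rigid vertex groups of $T$ fix rigid vertices.

Each surface of $T$ has elliptic boundary, so $T'$ cuts it along disjoint curves. Each non-abelian subsurface obtained lies in a rigid vertex group or has finite index in a surface group. This proves (a), and shows that restrictions of variants are non-degenerate.

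An exceptional surface yields only one non-abelian subsurface, with $\chi=-1$. This subsurface lies in a rigid vertex group or equals a surface of $T'$, and the remaining parts are annuli and Möbius bands. The condition on its fixed subgroup follows by uniqueness of roots. Finally, abelian vertex groups of $T$ lie in rigid or abelian vertex groups of $T'$, which gives the congruence condition. ∎

**Lemma 2.2.** *Let $(E,A_0)$ and $(C_0,A_0)$ be indecomposable pairs with $1\ne A_0\le C_0\le E$. Suppose the minimal $C_0$-subtree of the JSJ tree of $E$ has no surface vertex. Then an $m$-variant $f$ of $(E,A_0)$ fixing $C_0$ is an $m$-variant of $(E,C_0)$.*

*Proof.* At each rigid vertex $u$, write $f|E_u=\mathrm{ad}(g_u)$. Then $g_{hu}=f(h)g_uh^{-1}$. On the $C_0$-subtree we have $g_u=1$, since $C_0\cap E_u$ is non-abelian.

Fold equivariantly to identify all rigid vertices of this subtree. The function $g_u$ is constant on each class of identified vertices, so $f$ is a conjugation on its stabilizer. Apply Lemma 2.1(b) to the folded tree. ∎

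## 3. Closed subgroups

Let $A\le B$ with $A$ non-abelian. A homomorphism $f:\langle x\rangle\to B$ *satisfies a new equation* if $w(fx)=1\ne w(x)$ for some word $w$ with coefficients in $A$.

**Definition.** $A$ is *closed* in $B$ if, for every indecomposable pair $(E,A_0)$ with $1\ne A_0\le A$, $E\le B$ and $E\not\le A$, and for every $m$, some $m$-variant $E\to B$ satisfies a new equation.

Call $A_0$ *large* for $E=\langle A_0,x\rangle$ if every homomorphism $E\to B*B$ fixing $A_0$ extends to $\langle A,x\rangle$ fixing $A$. By Noetherianity, this holds after enlarging $A_0$. Automorphisms and free splittings of $E$ relative to a large $A_0$ extend to $\langle A,x\rangle$.

An *$m$-obstruction* is a pair violating the definition, with $A_0$ large. By Lemma 2.1, enlarging $A_0$ preserves a violation. So obstructions exist whenever $A$ is not closed.

**Lemma 3.1.** *Given a finite tuple $x$ in $B$, finitely many inequations over $A$ that it satisfies, and $m$, there is a homomorphism $g:\langle A,x\rangle\to B$ over $A$ preserving these inequations such that $g(x)$ lies in $A$ or generates an $m$-obstruction over some $A_0$. We may require $g$ to embed any finitely many $m$-obstructions in $\langle A,x\rangle$ as obstructions.*

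*In particular, if $A$ is closed then $A\prec_1B$. If also $B\models\mathsf T$, then $A\models\mathsf T$.*

*Proof.* Take $A_0$ large. If $\langle A_0,x\rangle$ splits freely relative to $A_0$, retract it onto the smallest free factor containing $A_0$, preserving the inequations. If it is indecomposable and a variant $f$ satisfies a new equation, apply some $f\alpha$ that preserves the inequations, using (F3).

Either map is non-injective on $\langle A,x\rangle$, so the process stops. By Lemma 2.1, each step restricts to a variant of every given obstruction.

For the last assertion, take $m=p$ and let $x$ commute with a given $a\in A\setminus\{1\}$ without being a $p$th power. Every step preserves both properties of $x$. ∎

Given $m$ and a finite set $S\subset E\setminus\{1\}$, call a non-degenerate $h:E\to G$ *$S$-reducible in $G$* if some $h'\sim_mh$ kills an element of $S$.

**Proposition 3.2.** *(a) For each pair $(E,A_0)$ with a JSJ tree and each $m$, there are $S$ and $N$ with the following property. In any $G\models\mathsf T_0$, a homomorphism $A_0\to G$ has at most $N$ classes of non-degenerate extensions that are not $S$-reducible. If $A_0=1$, we can take $N=0$.*

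*(b) If $A\models\mathsf T_0$ and $A\prec_2B$, then $A$ is closed in $B$.*

*Proof.* (a) First let $G=F$ and $A_0\ne1$. Suppose no $S$ makes the number of classes always finite. Let $S$ exhaust $E\setminus\{1\}$. We can choose irreducible $h_n$, shortest in their classes, with $\ell(h_n,E)\ge n\,\ell(h_n,A_0)\ge n$. This contradicts (F2). Now (F5) gives $N$.

If $A_0=1$ and irreducible maps exist for every $S$, then (F2) gives a stably injective sequence of bounded length. This embeds $E$ in $F$, which is impossible. In both cases the resulting assertion is a ∀∃ sentence, so it holds in $G$.

(b) Since $B\prec_1A^*$ for some ultrapower, we may assume $A\prec B$. The inclusion of $E$ is either $S$-reducible or belongs to one of finitely many classes, all represented in $A$. In either case, a variant satisfies a new equation. ∎

**Lemma 3.3.** *For finite free products with at least two non-trivial factors:*

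*(a) $\ast_i\prod_nK_{i,n}$ is closed in $\prod_n\ast_iK_{i,n}$.*

*(b) Free products preserve $\prec_1$ and $\prec_2$.*

*(c) A free product satisfies $\mathsf T_0$ if and only if each factor satisfies $\mathsf T_0$ or is an abelian group $Z$ with $[Z:Z^p]\le p$ for all $p$.*

*Proof.* (a) Represent an obstruction by a sequence of homomorphisms, and enlarge its base to meet two factors. Apply (F2)(a) to the Bass–Serre trees. Some variant has bounded syllable length, so its image lies in $\ast_i\prod_nK_{i,n}$. It therefore satisfies a new equation, a contradiction.

Parts (b) and (c) follow from (a), Lemma 3.1 and the ultrapower criteria of §2. For necessity in (c), a non-abelian free factor is existentially closed. ∎

**Lemma 3.4.** *Let $B$ be closed in $N$, and let $(E,B_0)$ be an indecomposable pair in $N$ with $1\ne B_0\le B$. Choose some abelian vertices $w$ of its JSJ graph whose groups meet conjugates of $B_0$ non-trivially. Form $E^-\le E$ by replacing each $E_w$ with the subgroup $P_w$ generated by its incident edge groups.*

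*If $E^-\not\le B$, then for each $m$ some $m$-variant of $E$ satisfies a new equation over $B$ and is a conjugation on each chosen $E_w$.*

*Proof.* Each $P_w$ is elliptic in every splitting of $E^-$ relative to $B_0$ and the non-cyclic abelian subgroups. Such splittings therefore extend to $E$. So $(E^-,B_0)$ is indecomposable, and its induced tree is a JSJ tree.

Take a variant of $E^-$ satisfying a new equation. By malnormality it is a conjugation on each $P_w$. Extend it by the same conjugation on $E_w$. ∎

**Proposition 3.5.** *Let $B\models\mathsf T_0$ and $B\prec N$. For any family of pairwise non-conjugate maximal abelian subgroups $Z\le B$, the group $B^+=\langle B,C_N(Z)\rangle$ is the amalgam of $B$ with the groups $C_N(Z)$ along the $Z$. It is closed in $N$.*

*Proof.* Let $C_0$ be generated by a finitely generated non-abelian $B_0\le B$ and finitely generated subgroups of finitely many $C_N(Z)$, each meeting $B_0$ non-trivially. Suppose $(E,C_0)$ is indecomposable and no $m$-variant satisfies a new equation over $B^+$.

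Then $(E,B_0)$ is indecomposable. Each of the chosen abelian subgroups lies in the vertex group of $B_0$ or in an adjacent abelian vertex group. Form $E^-$ at these abelian vertices. Lemmas 3.4 and 2.2 force $E^-\le B$. Thus $E\le B^+$, which proves closedness.

Applied to $E=C_0$, this description shows that $C_0$ lifts to the abstract amalgam. Hence $B^+$ is that amalgam. ∎

**Proposition 3.6.** *Let $C=B\cup\Sigma$ be a surface floor over a countable $B\models\mathsf T_0$. Then $C$ embeds over $B$ as a closed subgroup of some $N\succ B$. Moreover, every formula over $B$ true in $N$ of a tuple $c\in C$ is true in $B$ of some $r\gamma(c)$.*

*Proof.* Fix a finite tuple $c$ generating $C$ over $B$. Consider the complete types over $B$ that define embeddings of $C$ and are limits of types of the tuples $r\gamma(c)$. By (F3), they form a non-empty compact metrizable $\Gamma$-space. Let $\Omega$ be a minimal non-empty closed invariant subset.

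For each isomorphism type of obstruction over $C$, including its base and modulus, the points of $\Omega$ over which it occurs in an elementary extension form a closed set. There are countably many such sets, by Noetherianity. By Baire's theorem, some $p\in\Omega$ lies in none of their boundaries. Realize $p$ in a saturated $N$, and identify $C$ with its image.

Call $\Gamma_0\subset\Gamma$ *syndetic* if finitely many of its right translates cover $\Gamma$. By minimality, $p$ returns to each neighbourhood along a syndetic set. Consequently, given an obstruction, a syndetic set of $\gamma$ extend to isomorphisms from it to other obstructions. By Lemma 3.1, any finitely many obstructions embed over $C$ in a single one.

Suppose there is an obstruction $(E,C_0)$. We may take $C_0=B_0\cup\Sigma$, so that $(E,B_0)$ is indecomposable. Let $T$ be its JSJ tree and put $\pi=\pi_1\Sigma$. We exclude four cases.

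*Case 1: $\pi$ fixes a rigid vertex.* Choose such an obstruction minimizing the number of $E$-orbits of edges in the minimal $C_0$-subtree $T_0$. Every abelian vertex group of $T_0$ meets a conjugate of $B_0$. Form $E^-$ at these vertices.

If $E^-\le B$, the generators of $\pi$ are conjugate to a tuple in $B$. This is a formula in $p$. By recurrence, a finite-index subgroup of $\Gamma$ acts on $\pi$ by conjugations of $N$. This is impossible for a non-trivial twist power, because it fixes a non-abelian subgroup of $\pi$ pointwise.

Lemma 3.4 therefore gives a variant $f$ satisfying a new equation. On $C_0$, it is obtained by twisting along the edges of $T_0$ by elements of $N$ centralizing the edge groups. By Lemma 3.1, we may assume that $E$, $f(E)$, these elements and the witnesses that $f$ is a variant all lie in an obstruction $E'$. Enlarge its base to contain the coefficients of the new equation.

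By Lemma 2.1, each edge of $T_0$ maps to an edge or vertex of the JSJ tree of $E'$. By our minimal choice, no edge is collapsed and no two orbits are identified. The same twists thus define an automorphism $\beta$ of $E'$ agreeing with $f$ on $C_0$. By Lemma 2.2, $\beta^{-1}f$ is a variant of $(E,C_0)$ satisfying a new equation. This is a contradiction.

*Case 2: $\pi$ is not elliptic.* Some essential non-peripheral simple curve $g$ lies in an edge group. Let $\psi\in\Gamma$ be pseudo-Anosov. A syndetic set contains $\gamma=\psi^n\phi$ with $n$ arbitrarily large and $\phi$ in a fixed finite set. For large $n$, the curves $g$ and $\gamma g$ fill $\Sigma$. In an obstruction containing both $E$ and its $\gamma$-translate, $\pi$ then fixes a rigid vertex. This is Case 1.

*Case 3: $\pi$ has index $d>1$ in a surface group $X$.* Euler characteristic bounds $d$, so choose it maximal. In an obstruction containing $E$ and a translate, the two copies of $X$ coincide. Thus a finite-index subgroup of $\Gamma$ extends to automorphisms of $X$.

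If a power of an infinite-order twist about $g$ descends to the surface of $X$, then $g$ is the full preimage of a curve. So $g$ is a proper power in $X$. Since $d>1$, the surface $\Sigma$ contains a four-holed sphere, with boundary generators $x_1,\dots,x_4$. Put $u=x_1x_2$. The simple curves $x_2u^nx_3u^{-n}$ are not proper powers in $X$ for large $n$, because each has exactly one long $u$-block and one long $u^{-1}$-block. This is a contradiction.

*Case 4: $\pi$ is a surface vertex group.* Then $E=E_1\cup\Sigma$, where $(E_1,B_0)$ is indecomposable and $E_1\not\le B$. Take a variant of $E_1$ satisfying a new equation, and extend it by the identity on $C_0$. It is a variant of $(E,C_0)$: apply Lemma 2.1 to the JSJ tree of $E_1$ with $\Sigma$ added to its base vertex. This is a contradiction. ∎

## 4. Transferring formulas

Write $\forall_1$ for universal and $\forall_2$ for ∀∃. Consider the statement

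> $(H_\ell)$: if $A$ is closed in $B\models\mathsf T$, then $A\prec_\ell B$.

Lemma 3.1 proves $(H_1)$. We prove $(H_2)$ in §6.

**Lemma 4.1.** *Assume $(H_\ell)$. Let $B\models\mathsf T$ be countable, and let $\theta$ be a $\forall_\ell$ formula over $B$.*

*(a) If $B*K\models\mathsf T$, then $B\prec_\ell B*K$. For free products satisfying $\mathsf T$, the inclusion of Lemma 3.3(a) is $\prec_\ell$.*

*(b) A surface floor $C=B\cup\Sigma$ satisfies $\mathsf T$, and $B\prec_2C$. If $C\models\theta(c)$, then $B\models\theta(r\gamma c)$ for some $\gamma$.*

*(c) If $\theta$ has a solution in $B*F_k$, it has one in $B$.*

*Proof.* The inclusions in (a) are closed. Part (b) follows from Proposition 3.6. For (c), it suffices to treat $k=1$. Choose non-commuting $u,v\in B$. The group
$$\langle B,x,y,z,t\mid[x,y][z,t]=[u,v]\rangle$$
is a surface floor both over $B*\langle z\rangle$ and over $B$. Apply (b) twice. ∎

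Let $K$ have an admissible tree, and fix a graph-of-groups presentation. A *finite part* $E_*\le K$ is given by a finite connected subgraph with finitely generated subgroups of its vertex and edge groups. We require non-trivial edge groups and full surface groups.

At an abelian vertex $w$, let $P_w$ be generated by all incident edge groups of $K$. An *$m$-substitution* consists of homomorphisms
$$\sigma_w:E_{*w}P_w\to K_w$$
that fix $P_w$ and agree with the inclusion modulo $K_w^m$. It defines $\sigma:E_*\to K$, fixing the other vertex groups and the stable letters.

**Lemma 4.2.** *Assume $(H_\ell)$. Let $B=K*B'$ be a countable model of $\mathsf T$ satisfying $\theta(e)$, where $e\in E_*$ and $\theta$ is a $\forall_\ell$ formula over $B'$. There are $m$ and finite sets $S_w\subset E_{*w}P_w\setminus\{1\}$ such that $B\models\theta(\sigma e)$ for every $m$-substitution killing no element of the $S_w$.*

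*Proof.* Otherwise, take an ultralimit of counterexamples. This gives injections $\sigma_w$ into $K_w^*$ that fix $P_w$ and are congruent to the inclusion modulo every $m$, while $\theta(\sigma e)$ fails.

By quantifier elimination for $(\mathbb Z,+)$ with divisibility predicates, these injections are partial elementary maps. In a suitable $N\succ B^*$, they extend to automorphisms of the groups $C_N(K_w)$. So $\sigma$ extends to an automorphism, fixing $B'$, of the amalgam $B^+$ in Proposition 3.5. Since $B^+\prec_\ell N$, we get $N\models\theta(\sigma e)$, a contradiction. ∎

## 5. Unions of indecomposable groups

**Proposition 5.1.** *Let $(E_n,A_n)$ be increasing indecomposable pairs, with the $A_n$ all trivial or all non-abelian. Put $K=\bigcup E_n$ and $A=\bigcup A_n$. A non-trivial element lying in no rigid or abelian JSJ vertex group of any $E_n$ has cyclic centralizer in $K$. Moreover, one of the following holds.*

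*(I) Some $K*F_k$ is a surface floor over a subgroup $K_1\ge A$, and there is a finitely generated subgroup of $K$ on which every $r\gamma$ is non-injective.*

*(II) $K$ has an admissible tree and a finite part $E_*\ge E_0$ with the following property. Given finite sets $S_w$ as above, for infinitely many $n$ and all $m$, every $m$-variant $f:E_n\to K$ agrees on $E_*$ with some $\beta\sigma$. Here $\beta\in\mathrm{Aut}(K)$ fixes $A$, and $\sigma$ is an $m$-substitution that kills an element of $S_w$ only if $f$ does.*

*Proof.* Suppose $A=1$ and infinitely many $E_n$ are closed surface groups. The chain then stabilizes. There is an epimorphism $K\to F_2$ sending a standard generator $a$ to a basis element. Cutting along $a$ exhibits $K*\mathbb Z$ as a floor over $\langle a\rangle*\mathbb Z$, so (I) holds. We may therefore assume that all $E_n$ have JSJ trees $T_n$.

*The limit tree.* Fix $j$. Choose a maximal system of disjoint essential non-peripheral curves on the surfaces of $T_j$, each lying in a rigid vertex group or edge group of some later $T_n$. This property persists by Lemma 2.1. Cutting along these curves gives a splitting of $E_j$ whose vertex groups are elliptic in $T_n$ for all large $n$. Its edge groups are non-trivial, so acylindricity bounds the displacement of $E_j$ in $T_n$.

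Thus $K$ preserves a connected component of $\prod T_n$. Let $T$ be its minimal subtree, with vertex types inherited from the $T_n$. Its edge groups are non-trivial, by indecomposability.

Let $v=(v_n)$ be a surface vertex in the minimal subtree of $E_j$. The group $(E_j)_v$ is finitely generated and freely indecomposable relative to its edge groups. By (F4), it has finite index in $(E_n)_{v_n}$ for almost all $n$, and Euler characteristic bounds this index. It follows that $K_v=(E_n)_{v_n}$ for almost all $n$. Every boundary subgroup carries an edge, since otherwise some $E_j$ would split freely relative to $A_j$. Hence $T$ is admissible, which also proves the assertion about centralizers.

*The alternative.* Choose a finite part $E_*\ge E_0$. For almost all $n$, a variant $f$ of $E_n$ is a conjugation on the rigid vertex groups, edge groups and boundary subgroups of $E_*$.

Suppose its restriction $p$ to some surface group $\pi_1\Sigma$ of $E_*$ is not an isomorphism onto a conjugate. If $\Sigma$ were exceptional, then $p$ would be injective, since non-abelian two-generator limit groups are free. It would also preserve a non-peripheral conjugacy class, contradicting (F4). So $\Sigma$ is not exceptional.

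Remove its interior from a graph of spaces for $K$. By (F4), after pinching, each part of $\Sigma$ maps into a component of the remainder, extending the attaching maps. Join these components by arcs and add enough circles. We obtain a map of $\Sigma$ into the resulting space, extending the attaching maps, through which $p$ factors. Its image is non-abelian, so it defines a floor structure on some $K*F_k$.

If a curve was pinched, every $r\gamma$ is non-injective on $\pi_1\Sigma$. Otherwise the remainder is connected, we can take $k=0$, and $r$ is a proper retraction of $K$. Its kernel meets a finitely generated $\Gamma$-invariant subgroup. In either case (I) holds.

Now suppose $f$ maps every surface group of $E_*$ isomorphically onto a conjugate. Each such isomorphism comes from a homeomorphism compatible up to homotopy with the attaching maps, so it extends to an automorphism of $K$. After composing with the inverses, $f$ is a conjugation on every non-abelian vertex group of $E_*$. It then differs from an $m$-substitution by edge twists, with parameters in the groups $K_w$. These twists extend to automorphisms of $K$.

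Finally, for almost all $n$, the map $\sigma_w$ agrees up to conjugation with $f$ on $\langle E_{*w},S_w\rangle$. This gives (II). ∎

## 6. The reduction theorem

### Towers and free decompositions

**Lemma 6.1.** *Let $U$ be a surface or abelian floor over $G$. Let $r:U\to G$ be a retraction, non-abelian on the surface if there is one. If $r(b)$ lies in a tower $G_1\le G$ over $A$, then $b$ lies in a tower over $A$ contained in $U$.*

*Proof.* Realize $r$ by a retraction of spaces and pull back the cover corresponding to $G_1$. The resulting space has group $r^{-1}(G_1)$. It consists of a space for $G_1$ with covers of the floor attached.

A compact cover of the surface contributes a surface floor. A non-compact cover collapses to a graph containing its boundary, so it contributes free generators. A cover of an abelian floor contributes an abelian floor or a free generator. The tuple $b$ involves only finitely many of these. ∎

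Fix a countable $A\models\mathsf T_0$. In this section, an *extension* is a countable model of $\mathsf T_0$ in which $A$ is closed. All extensions embed over $A$ in one elementary extension of $A$, so Noetherianity applies to them uniformly.

A *decomposition* is an expression
$$B=K_0*\dots*K_s*F_k,\qquad A\le K_0,\quad K_i\ne1.$$
The conjugates of the $K_i$ are its vertex groups. If the Kurosh decomposition of $H\le B$ has $p$ non-trivial vertex factors and free rank $q$, put $\kappa(H)=(p+q,q)$, ordered lexicographically. Stallings folding gives:

> **(∗)** Let $H'$ be generated by $H$ and overgroups, within vertex groups, of its vertex factors. Then $\kappa(H')\le\kappa(H)$. Equality holds only if $H'$ is the free product obtained by enlarging those factors.

Indeed, a fold either is an isomorphism preserving vertex groups, or merges two non-trivial vertices, or lowers $q$ by one while raising $p$ by at most one.

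A subgroup is *full* if it contains $A$, has finite $\kappa$, and contains every vertex group that it meets non-trivially. By (∗), any $H\ge A$ of finite complexity lies in a smallest full subgroup, of complexity at most $\kappa(H)$. Full subgroups of extensions are extensions, by Lemma 3.3.

A *block* is a non-cyclic subgroup, generated by finitely many elements and conjugates of $A$, that is freely indecomposable relative to the conjugates of $A$ it contains. Two blocks meeting non-trivially generate a block. The maximal directed unions of blocks are the *components*.

A component containing no conjugate of $A$ is a directed union of one-ended limit groups. The component containing $A$ is a directed union of groups that are finitely generated over $A$ and indecomposable relative to $A$. To see this, add to a block the elements conjugating $A$ to its other copies.

**Lemma 6.2.** *Every extension $B$ is an increasing union of extensions $B_n$ with decompositions whose vertex groups are components of $B$, each $B_n$ full in the next.*

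*Proof.* Consider the subgroups containing $A$ and a given finite set that are generated by finitely many elements and conjugates of $A$. Choose one whose relative Grushko decomposition has least complexity. By (∗), adjoining a block that meets it only enlarges one factor. The union of these enlargements is a finite free product of components and a free group, and contains every component it meets.

Repeating this gives the $B_n$. Each component is a free factor of almost all $B_n$, so it is maximal abelian or existentially closed in $B$. Apply Lemma 3.3. ∎

### Statement and proof

We consider two kinds of class $\mathcal C$ of pairs $(B,b)$, where $B$ is an extension and $b$ is a tuple of fixed length.

- *Tower kind:* $b$ lies in no tower over $A$ inside $B*F_\omega$.
- *Formula kind:* $B\models\mathsf T$ and $B\models\theta(b)$, for a fixed $\forall_\ell$ formula $\theta$ over $A$. Here we assume $(H_\ell)$.

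We require the following property.

> **(O)** Suppose $(B,b)\in\mathcal C$ and $B=\bigcup B_n$, where the $B_n$ are extensions with decompositions, each full in the next. If $b\in B_0$, then $(B_0,b)\in\mathcal C$.

Property (O) is automatic for the tower kind and for $\ell=1$.

**Theorem 6.3.** *A non-empty class $\mathcal C$ satisfying (O) has a member of the form $(A*F_k,b)$.*

*Proof.* Call a decomposition of a member *minimal* if no proper full subgroup contains $b$. Its complexity is bounded in terms of the length of $b$. Consider the members with minimal decompositions of the greatest possible complexity.

A *frame* in such a member is a subgroup $E\ni b$, finitely generated over $A$, with $\kappa(E)=\kappa(B)$. By (∗), we may write
$$E=Y_0*\dots*Y_s*F_k\ \le\ B=K_0*\dots*K_s*F_k .$$
By Noetherianity, choose a frame of which no proper quotient over $A$ is a frame.

**Step 1: each $Y_i$ lies in a non-abelian component.**

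Use Lemma 6.2, and let $B''$ be the smallest subgroup containing $b$ that is full for the decomposition into components. Write $\kappa'$ for this finer complexity. By (O), $B''$ is a member, so
$$\kappa(B)\le\kappa(B'')\le\kappa'(B'')\le\kappa(B).$$
Thus $B$ is obtained from $B''$ by enlarging its vertex groups, each of which is a component. By Lemma 6.2, $B''$ is a free factor of a subgroup containing $E$. Hence $E\cap B''$ is a free factor of $E$.

In the Bass–Serre tree of the displayed decomposition, distinct translates of the subtree of $E$ share no edge. So the core graph of $E\cap B''$ maps to that of $B''$ injectively on edges. Deleting edges and splitting vertices do not increase $\kappa$. Therefore $E\cap B''$ is a frame, and our choice of $E$ gives $E\le B''$. Replace $B$ by $B''$.

Fix $i$. Put $A'=A$ if $i=0$ and $A'=1$ otherwise. Given a homomorphism $Y_i\to K$ over $A'$, let $B(K)$ be obtained by replacing $K_i$ with $K$, and evaluate $b$ by the same words. Let $\mathcal C_i$ consist of the groups $K$, with such homomorphisms, for which this is a member with minimal decomposition. The homomorphism is then injective, by the choice of $E$.

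Minimality is witnessed by finitely many equations and inequations in finitely many elements of $K$. They record how $B(K)$ is generated from $A$ and $b$ by successively adjoining vertex groups that are met.

The argument above shows that for every $K\in\mathcal C_i$, the group $Y_i$ lies in a component that also belongs to $\mathcal C_i$. Suppose this component $Z$ is abelian. We claim that $\mathbb Z\in\mathcal C_i$, which is absurd because $\mathbb Z$ has no component. For the formula kind, use $Z\prec\mathbb Z^*$, Lemmas 3.3(b) and 4.1(a), and Łoś's theorem. For the tower kind, take a finitely generated subgroup of $Z$ containing $Y_i$ and the witnesses of minimality. Retract it onto a cyclic summand, preserving the inequations, and apply Lemma 6.1.

**Step 2: a generic construction.**

A *condition* is a finite conjunction, realized in $\mathcal C_i$, concerning a tuple $e$ that extends generators of $Y_i$ over $A'$. Its terms are equations and inequations over $A'$. For the formula kind we also allow terms "$w(e)$ is not a $p$th power".

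A condition is *isolated* if all its realizations satisfy the same equations over $A'$. By Noetherianity, every condition becomes isolated after adding equations. An isolated condition determines the group $\langle A',e\rangle$.

Build successively stronger isolated conditions $\chi_n(e_n)$, realized in $K^{(n)}\in\mathcal C_i$, with $\chi_0$ witnessing minimality. Attend to the following countably many tasks.

1. For each existential formula about earlier elements, add witnesses if this is consistent.
2. If $i=0$, add variants witnessing that $A$ is closed.
3. For the formula kind, given $g\ne1$ and $p$, add an element commuting with $g$ and require that it is not a $p$th power.

Let $K=\bigcup\langle A',e_n\rangle$. Task 1 gives $K\prec_1\prod K^{(n)}$, so $B(K)\prec_1\prod B(K^{(n)})$ by Lemma 3.3. With tasks 2 and 3, this shows $K\in\mathcal C_i$ for the formula kind. For the tower kind, a tower containing $b$ would involve only some $\langle A',e_n\rangle$ and would embed in $B(K^{(n)})*F_\omega$. So again $K\in\mathcal C_i$.

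*We claim that some isolated condition has a non-abelian group that is freely indecomposable relative to $A'$.* By Step 1, for large $n$ we have $\langle A',e_n\rangle=E'*E''$, with $E'\ge Y_i$ non-abelian and indecomposable. For the tower kind, a suitable retraction onto $E'$ preserves $\chi_n$, so $E''=1$.

For the formula kind, let $\chi'$ consist of defining equations for $E'$ and the non-power requirements on elements conjugate into $E'$. Add inequations keeping non-trivial and distinct the $E'$-syllables of the reduced and cyclically reduced words in $\chi_n$. If $K'\in\mathcal C_i$ realizes $\chi'$, the induced map $E'*E''\to K'*K$ realizes $\chi_n$. Also $K'*K\in\mathcal C_i$, by Lemma 4.1(a). Thus $\chi'$ is isolated, which proves the claim.

**Step 3: the contradiction.**

Repeat the construction, starting from the condition just found. Write $E_n=\langle A_n,e_n\rangle$, where the $A_n$ are large, contain the coefficients of $\chi_n$, and exhaust $A'$. This time, perform task 3 for $g$ only once $g$ lies in a rigid or abelian JSJ vertex group of $E_n$. By Lemma 2.1, that property persists.

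Inductively, all $E_n$ are indecomposable. Indeed, all elements subject to non-power requirements lie in the factor containing the preceding group. Any other factor could be retracted away, contrary to isolation. The elements omitted from task 3 have cyclic centralizers by Proposition 5.1. So the new limit $K$ belongs to $\mathcal C_i$.

Suppose $K\ne A'$. We will find a non-injective homomorphism on some $\langle A',e_n\rangle$ whose image realizes $\chi_n$, contradicting isolation. Apply Proposition 5.1.

*Alternative (I).* Take $n$ so large that every $r\gamma$ is non-injective on $E_n$. The group $B(K_1)$ is existentially closed in $B(K)*F_k$, so it is an extension, and its centralizers are unchanged. For the formula kind, Lemma 4.1 gives an $r\gamma$ preserving both $\theta$ and $\chi_n$. For the tower kind, use (F3) and Lemma 6.1.

*Alternative (II), formula kind.* Apply Lemma 4.2 to $\theta\wedge\chi_0$, obtaining $m$ and $S_w$. Choose $n$ as in (II), and multiply $m$ by the primes occurring in $\chi_n$. Closedness, or Proposition 3.2(a) if $i>0$, gives an $m$-variant $f:E_n\to K$ that is non-injective over $A'$. By (F3), we may assume it preserves the inequations of $\chi_n$ and kills nothing in the $S_w$.

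Since $f|E_*=\beta\sigma$, the map $f$ preserves $\theta\wedge\chi_0$. Every later non-power requirement concerns an element of a rigid or abelian vertex group, so $f$ preserves it too.

*Alternative (II), tower kind.* Let $\bar P_w$ be the root closure of $P_w$ in $K_w$. If $E_{*w}\le\bar P_w$ for every $w$, all substitutions are trivial. Then $f$, chosen as above, agrees on $E_*$ with an automorphism, and we are done.

Otherwise choose $w$ with $E_{*w}\not\le\bar P=\bar P_w$. Write $K=K^-*_{\bar P}K_w$, with $E_*\le\langle K^-,E_{*w}\rangle$. By (F3), $K^-\prec_1K$. Choose $E_n\ge E_*$. It lies in some $K^-*_{\bar P}(\bar P\times V)$ with $V$ finitely generated. Let $V_n$ be a complement of $E_n\cap\bar P$ in $E_n\cap K_w$.

In the induced graph of groups for $E_n$, alter the inclusion at the vertex $w$ so that $V_n$ goes to a new direct factor $V_n'$. Keep the base edge as an orbit representative. This embeds $E_n$ in $K^-*_{\bar P}(\bar P\times V\times V_n')$. Now retract $V\times V_n'$ into $E_n\cap\bar P$, preserving the inequations of $\chi_n$.

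The resulting map is non-injective on $E_n\cap K_w$. On $E_*$ it agrees with a retraction of the tower $\langle K^-,V_n\rangle\le K$. Lemma 6.1 therefore shows that it gives a member of $\mathcal C_i$.

All cases contradict isolation, so $K=A'$. This is impossible for $i>0$. Hence $s=0$ and $A\in\mathcal C_0$, as required. ∎

**Corollary 6.4.** *If $A$ is closed in $B\models\mathsf T_0$, every finite subset of $B$ lies in a tower over $A$ inside $B*F_\omega$.*

*Proof.* For countable groups, Theorem 6.3 shows that the class of tower kind is empty. In general, take a countable elementary subpair $(A',B')$ containing the subset, and a tower $U$ over $A'$. The pair $(A,B)$ embeds in an ultrapower of $(A',B')$. Normal forms in $U^*$ show that $\langle A,U\rangle$ is the corresponding tower over $A$. ∎

**Corollary 6.5.** *$(H_2)$ holds.*

*Proof.* By Löwenheim–Skolem, we may assume that the groups are countable. By Theorem 6.3 with $\ell=1$ and Lemma 4.1(c), a universal formula over $A$ with a solution in $B$ has one in $A$. ∎

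## 7. A bound for chains of free groups

Proposition 3.2 bounds irreducible classes in one group. We need a bound when each solution is irreducible only in its own member of a chain.

**Theorem 7.1.** *Let $(E,E_0)$ be an indecomposable pair with $E_0\ne1$, and let $m\ge1$. There are $S$ and $N$ with the following property. Let $G_1\le\dots\le G_N$ be finitely generated free groups. Suppose the non-degenerate maps $h_j:E\to G_j$ agree on $E_0$, and $h_j$ is not $S$-reducible in $G_j$. Then $h_i\sim_1h_j$ in $G_j$ for some $i<j$.*

We assume the theorem fails, take three independent copies of a limiting solution, and use their cyclic symmetry to produce infinitely many scales of length in a finitely generated group.

### 7.1 Three copies of a limiting solution

An ultraproduct of counterexamples gives a chain $H_1\le H_2\le\cdots$ of internal subgroups of an ultraproduct $M$ of free groups. Here *internal* means an ultraproduct of subsets. It also gives maps $h_j:E\to H_j$, agreeing on $E_0$, such that:

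- every map $m$-equivalent to $h_j$ in $H_j$ is injective;
- $h_i\not\sim_1h_j$ in $H_j$ for $i<j$.

Put $H=\bigcup H_j$, a model of $\mathsf T_0$. Fix a non-principal ultrafilter and put $H'=\prod H_n\le H^*$. Let $\tilde H$ and $H^\sharp$ be generated by the centralizers of the non-trivial elements of $H$, taken in $H'$ and $H^*$ respectively. Replace $h=(h_n):E\to H'$ by an $m$-equivalent map whose set of equations over $\tilde H$ is maximal. It is still injective.

By Proposition 3.5 and Corollary 6.4, $h(E)$ lies in a tower over $H^\sharp$. No floor of this tower extends the centralizer of a conjugate of an element of $H$, since those centralizers are already full. Taking finitely many generators, we find that $h(E)$ lies in a subgroup $U$ that is a tower with the same floors over
$$D^+=A_0*_{Z_j}(Z_j\times V_j^+).$$
This notation means finitely many centralizer extensions of a finitely generated $A_0\le H$ containing $h(E_0)$. The centralizers in $H$ of the $Z_j$ are pairwise non-conjugate, and $V_j^+\cap H=1$. Put
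$$V_j=V_j^+\cap H',\qquad D=A_0*_{Z_j}(Z_j\times V_j),\qquad P=\langle D,h(E)\rangle.$$
We may take $D$ large relative to $\tilde H$. By maximality and Lemma 2.1:

> **(†)** Every $m$-variant of $(P,D)$ in $H'$ satisfies exactly the same equations over $\tilde H$ as the inclusion.

Represent the inclusion by maps $y_n:P\to H_n$ fixing $A_0$. If $P=D$, the fixed subgroups of $h(E)$ are conjugate into $A_0$. Then $y_nh\sim_1y_{n'}h$ in $H_{n'}$ for suitable $n<n'$, a contradiction. So $P\ne D$, and $(P,D)$ is indecomposable.

Put $D_3=A_0*_{Z_j}(Z_j\times V_j^3)$. Form $L$ by amalgamating three copies $P^{(i)}$ to $D_3$ along the three copies $D^{(i)}$ of $D$. Define $D_3^+$ and $U_3$ similarly from $D^+$ and $U$.

An element of $D_3$ that fixes two edges of the tree of this amalgam is elliptic in the centralizer-extension splitting of $D_3$. So it commutes with a non-trivial element of a conjugate of $A_0$. The same holds for $D_3^+$. Hence the subgroups extended by abelian floors of $U$ stay maximal abelian when the copies are attached, and $U_3$ is a tower over $A_0$.

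**Lemma 7.2.** *The natural map $L\to U_3$ is injective. The centralizer in $L$ of a non-trivial element of $P^{(i)}$ lies in $P^{(i)}$ or in a conjugate of $D_3$.*

*Proof.* The reduced form of $q\in(P\cap D^+)\setminus D$ has at least two syllables in the sets $V_j^+\setminus V_j$. Indeed, a single such syllable would belong to $P\le H'$. After multiplying by elements of $D$, we may assume that $q$ begins and ends with such syllables.

Consider a reduced word $d_0q_1d_1\cdots q_kd_k$ of $L$, with $k\ge1$ and every $q_l$ of this form. Only the end syllables of the $q_l$ can merge in $D_3^+$. A merged syllable could vanish only if $q_l$, $d_l$ and $q_{l+1}$ belonged to the same copy, which reducedness excludes. So the word is non-trivial. If its value lies in $D^{+(i)}$, its initial syllables show that $d_0$ and $q_1$ both belong to copy $i$.

In an arbitrary reduced word of $L$, group the letters between consecutive letters outside $D_3^+$. By the preceding paragraph, the result is reduced in $U_3$. This proves injectivity.

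If a non-trivial element of $P^{(i)}$ fixes only one $P$-vertex, its centralizer fixes that vertex. Otherwise it commutes with a conjugate of some $a\in A_0\setminus\{1\}$. The centralizer of $a$ in $U_3$ lies in $A_0$ or in an $A_0$-conjugate of some $Z_j\times(V_j^+)^3$. Retracting onto each copy of $U$ shows that its intersection with $L$ lies in $D_3$. ∎

### 7.2 Twisting preserves independence

For $\mathbf n=(n_1,n_2,n_3)$, the maps $y_{n_i}$ define a homomorphism $L\to H$. We use the iterated ultrafilter with $n_1\ll n_2\ll n_3$. Modular automorphisms and twist exponents may be chosen coordinatewise in the ultraproduct $M$.

**Lemma 7.3.** *Fix twists in $\mathrm{Mod}_m(P,D)$ along the edges of one abelian splitting, by elements of its edge groups. Precompose each $y_{n_i}$ with powers of these twists, with exponents depending arbitrarily on $\mathbf n$. The resulting maps $L\to H$ are stably injective. This remains true if each $y_n$ is first replaced by $y_n\alpha_n$, with $\alpha_n\in\mathrm{Mod}_m$.*

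*Proof.* Let $x$ generate $P$. We prove the following by induction on $k\le3$. Let $w(x_1,\dots,x_k)$ have coefficients in $H$, and suppose $w(\rho_1x,\dots,\rho_kx)\ne1$ for some retractions $\rho_i:\langle H,U\rangle\to H$. Then $w$ is almost always non-trivial on $k$ twisted maps. This proves the lemma, by Lemma 7.2 and (F3). The case $k=0$ is trivial.

Suppose $w$ almost always vanishes. Fix $n_1,\dots,n_{k-1}$ and take the ultralimit in $n_k$. The first $k-1$ maps become maps into $\tilde H$. They are given by words in $y_{n_i}(x)$ and twisting parameters $\zeta\in I_\zeta^*$, where $I_\zeta\le H_{n_i}$ is the internal cyclic group of permitted parameters. The last map becomes an $m$-variant. By (†), we may replace it by the inclusion without losing the equation $w=1$. Only countably many parameters $\zeta$ occur altogether.

We construct a retraction $\pi:\langle H,U,\zeta\text{'s}\rangle\to H$ such that
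$$\pi(\zeta)\in I_\zeta,\qquad w(\rho_1x,\dots,\rho_{k-1}x,\pi x)\ne1.$$
First retract the floors of $U$, preserving this inequation. Conjugate the $\zeta$ into the ultrapowers of fixed representatives $Z$ of the centralizers of $H$. Write each $V_j^+$ as $V'\times V''$, where $V'$ consists of the elements with a power in $\langle Z,\zeta\text{'s}\rangle$. Retract $V''$ as well, again preserving the inequation.

Each element of $V'$ lies in some $(Z\cap H_l)^*$. Indeed, the $d$th roots in $Z$ of elements of $Z\cap H_{l_0}$ form a finite extension of that group. Thus the remaining requirements form a countable system, with each variable restricted to an internal subset of $M$ contained in $H$. The system is finitely satisfiable by Łoś's theorem. Countable saturation of $M$ gives $\pi$.

Now $w(x_1,\dots,x_{k-1},\pi x)$ contradicts the induction hypothesis. ∎

### 7.3 Symmetric subgroups

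Let $C_3$ permute the copies. Put
$$\hat D=D_3\rtimes C_3,\qquad \hat L=L\rtimes C_3=P*_D\hat D.$$
Call a subgroup *constant* if it is conjugate into $\hat D$. Since $D$ is torsion-free, a subgroup of order 3 lies in a unique conjugate of $\hat D$. Any virtually abelian subgroup containing it lies in the same conjugate.

Call two subgroups of order 3 *adjacent* if they generate a virtually abelian group. They then have a common fixed point in every tree. A group is *linked* if its subgroups of order 3 form a non-empty connected graph under adjacency. The Bass–Serre tree of $\hat D$ shows that $\hat D$ is linked.

A *piece* is a finitely generated non-constant subgroup $\hat Y\le\hat L$ with the following property. It is a vertex stabilizer in a bipartite $\hat L$-tree whose opposite class of vertices is $\hat L/\hat D$, and all its incident edge groups are linked. The group $\hat L$ is itself a piece.

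Write $Y=\hat Y\cap L$. Since $L$ is freely indecomposable relative to $D_3$, the incident edge groups are infinite, and $Y$ is freely indecomposable relative to its constant subgroups.

**Lemma 7.4.** *Let a piece $\hat Y$ act minimally on a tree with virtually abelian edge groups. Call an edge a torsion edge if its stabilizer has torsion.*

*(a) The tree obtained by collapsing the torsion edges extends to an $\hat L$-tree with the same edge orbits and stabilizers, in which $\hat D$ is elliptic.*

*(b) Some vertex group of the tree obtained by collapsing the other edges is a piece.*

*Proof.* For an incident edge group $C$ of the piece, let $S_C$ be the union of the fixed trees of its subgroups of order 3. It is connected and $C$-invariant. Distinct $S_C$ share no edge, and together they contain exactly the torsion edges. Collapsing those edges makes every $C$ elliptic, so we can refine the tree defining the piece. This proves (a).

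For (b), work in the other collapse. Join each vertex $v$ to every $C$ with $v\in S_C$. This incidence graph is a tree. Insert it in place of the vertex $\hat Y$, identifying $C$ with its adjacent vertex in $\hat L/\hat D$.

The new edge groups $C\cap\hat Y_v$ are linked. To see this, take a shortest chain in $C$ between two subgroups of order 3 fixing $v$. If a run of intermediate terms did not fix $v$, the two terms bordering that run would fix a common edge at $v$. They would then be adjacent, a contradiction.

Finally, if every $\hat Y_v$ were constant, each vertex would lie in only one $S_C$. There would be only one $C$, and $\hat Y$ would be constant. ∎

Apply this lemma to a Stallings–Dunwoody tree. Part (a) excludes trivial edge groups, and part (b) shows that **every piece contains a one-ended piece**.

Let $\hat Y$ be a one-ended piece. The group $Y$ is not abelian, since $\hat Y$ is not constant. If $Y$ were a closed surface group, a subgroup of order 3 would either centralize it or correspond to a cone point. In the first case $\hat Y$ would be constant. In the second, the corresponding linked edge group would be finite. Both are impossible.

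So $\hat Y$ acts on the canonical JSJ tree of $Y$. The same argument shows that a subgroup of order 3 fixing a surface vertex centralizes its surface group. Such a vertex is constant and has only torsion edges.

### 7.4 Descending through scales

Measure lengths using the maps $L\to H\le M$ and the Cayley trees of the free groups defining $M$. For a one-ended piece, let $\rho(Y)$ be the sum of the lengths $\ell$ of orbit representatives of its rigid vertex groups and edge groups. These groups are elliptic in all abelian splittings of $L$. Hence $\rho(Y)$ is unchanged by all the modifications allowed in Lemma 7.3.

*Only finitely many orders of magnitude occur among the $\rho(Y)$.* Each is comparable to the translation length of an element of $L$. Embed the free groups in $SL_2(\mathbb Q((t)))$ so that their Cayley trees, with edges of length 2, embed in the Bruhat–Tits tree. Translation lengths are then proportional to valuations of traces. In the ultraproduct, the traces of $L$ lie in a finitely generated field, on which the valuation has finite rank.

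The next lemma therefore gives a contradiction and completes the proof of Theorem 7.1.

**Lemma 7.5.** *Every one-ended piece $\hat Y$ contains a one-ended piece $\hat Y'$ with $\rho(Y')=o(\rho(Y))$.*

*Proof.* Put $\rho=\rho(Y)$. By Lemma 7.4(b), some component $T_1$ of the JSJ tree minus its open torsion edges has a piece $\hat Y_1$ as stabilizer. By Lemma 7.4(a), $T_1$ embeds in an $\hat L$-tree $R$ in which $\hat D$ is elliptic.

Take the splitting of $P$ induced by $R$, and replace its base vertex group $V\ge D$ by $V*_D\hat D$. This gives an $\hat L$-tree $R'$ and an equivariant map $R'\to R$ taking edges to edges. The edge groups of $R'$ are non-trivial subgroups of conjugates of $P$.

*First we make the vertex groups short.* Rigid vertex groups already have length $O(\rho)$.

Let $X$ be a surface group or a non-constant abelian vertex group of $T_1$. Its vertex lies in the minimal $R$-subtree of a conjugate of $P$. This conjugate meets $X$ in a finite-index subgroup in the surface case, and non-trivially in the abelian case. By Lemma 7.2, it contains $X$.

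The modular automorphisms of $X$ relative to its edge groups therefore extend to $P$, and act by conjugation on the other such vertex groups. By (†) and (F2)(a), we may replace $y_n$ by $y_n\alpha_n$ so that all these groups $X$ have length $O(\rho)$.

A constant abelian vertex group whose stabilizer in $\hat Y$ is torsion-free fixes a second vertex of $R$. It is therefore an edge group, and has length $O(\rho)$.

There remain abelian vertices $w$ with $\hat Y_w=Y_w\rtimes C_3$. Their incident edge groups in $T_1$ lie in $L$. Indeed, both adjacent vertex groups are elliptic in $R'$, and they fix distinct vertices, so their intersection fixes an edge of $R'$. Let $Z^-\le Y_w$ be generated by these edge groups, and replace $\hat Y_w$ by $Z^-\rtimes C_3$. This gives a subgroup $\hat Y^-$. The group $\hat Y_1$ is an amalgam of $\hat Y^-$ with constant groups along torsion edges, so $\hat Y^-$ is a piece by Lemma 7.4(b).

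*Next we make $Y^-$ short.* All its vertex groups now have length $O(\rho)$. A point of least displacement for a vertex group lies within $O(\rho)$ of the axis of each incident edge group. Twisting along that axis brings the points for adjacent vertex groups within $O(\rho)$ of each other. After these twists, which extend to $L$ through $R$, the group $Y^-$ has length $O(\rho)$.

Regard these as twists along $R'$. Round each twisting parameter to a power of an element of the corresponding edge group of $P^{(i)}$, chosen so that its twist lies in $\mathrm{Mod}_m$. The errors have translation length $O(\rho)$.

Every edge of the minimal $Y^-$-subtree of $R'$ has non-trivial stabilizer in $Y^-$, by relative indecomposability. So each error occurring in the image of a generator of $Y^-$ has its axis within $O(\rho)$ of the base point. Thus $Y^-$ still has length $O(\rho)$ after rounding.

The rounded maps are stably injective by Lemma 7.3. Choose a one-ended piece $\hat Y'\le\hat Y^-$. It has length $O(\rho)$, and (F2)(b) gives $\rho(Y')=o(\rho)$. ∎

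## 8. Proofs of the main theorems

**Proposition 8.1.** *Let $A$ be closed in a countable $M\models\mathsf T$. Every ∀∃ formula $\theta_0$ over $A$ with a solution in $M$ has a solution in $A$.*

*Proof.* **A simpler formula.** Consider an indecomposable pair $(E,E_0)$ with $E_0\ne1$, an embedding $E_0\to M$, and a modulus $m$. Choose $S$ satisfying both Proposition 3.2 and Theorem 7.1. List representatives in $M$ of the finitely many irreducible classes of extensions.

Call a non-degenerate extension *good* if it is $S$-reducible or $m$-equivalent to a listed one. The assertion that all non-degenerate extensions are good is a ∀∃ sentence over $M$. Call it a *test*.

In any model of $\mathsf T$ that contains $M$ and satisfies all tests, $M$ is closed. By $(H_2)$, the given solution of $\theta_0$ remains a solution there. Compactness therefore lets us replace $\theta_0$ by a formula $\theta(b)$ consisting of a quantifier-free formula and finitely many tests.

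**Ladders.** Let $G\models\mathsf T$ be an extension of $A$ with a decomposition. A *ladder* in $G$ consists of full subgroups
$$\langle A,b\rangle\le G_1\le\dots\le G_r\le G_{r+1}=G$$
and maps $h_j$, each violating one of our tests in $G_j$. We require the following for each $j\le r$.

- For each abelian vertex group $Z$ of the source of $h_j$, the group $G_{j+1}$ contains an element $z$ centralizing $h_j(Z)$ that is not a $p$th power in $G$ for any $p\mid m$.
- Choose a basis of a complement in $Z$ to the root closure of its edge groups. All maps obtained from $h_j$ by multiplying the images of these basis elements by powers $z^i$, $0\le i<m$, are good in $G_{j+1}$.

The elements $z$ generate the relevant centralizers modulo $m$th powers. So any map $1$-equivalent to $h_i$ in a later $G_j$ is good there. In particular, if $i<j$ and $h_i,h_j$ concern the same test, then $h_i\not\sim_1h_j$ in $G_j$.

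A ladder is described by finitely many words in the free generators and in finite tuples $d_i$ from the factors $K_i$. Each $G_j$ is a finite free product of copies of the $K_i$ and a free group. It is represented by a finite folded graph, and being folded is a quantifier-free condition on the $d_i$. We can therefore replace the pairs $(K_i,d_i)$ by others satisfying these conditions and the equations giving the inclusions. The result is another chain of full subgroups.

Embed each $K_i$ as an existentially closed subgroup of $F^*$ or $\mathbb Z^*$. By Lemma 3.3 and Łoś's theorem, we obtain a chain of free groups preserving the finitely many universal assertions of irreducibility and inequivalence. Theorem 7.1 now **bounds the length of all ladders**.

**A longest ladder.** Choose a ladder of maximal length among those with $G\models\theta(b)$. There is one of length zero in $M$. For $i>0$, replace $K_i$ by $F*K_i$. This preserves all the requirements, by Lemma 4.1(a). We use $A$ as the base group of $K_0$, and this copy of $F$ as the base group of each other $K_i$.

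Fix $i$ and vary $(K_i,d_i)=(K,d)$ among models of $\mathsf T$. Write $G(K)$ for the resulting top group. Consider the property that the same words define a ladder and that $G(K)\models\theta(b)$.

By Lemmas 3.3(b) and 4.1(a), this property and its negation are preserved by ultraproducts. It also passes to existentially closed submodels. By the standard definability and preservation theorems, it is expressed modulo $\mathsf T$ by a ∀∃ formula in $d$. Let $\mathcal C$ be the corresponding class of formula kind.

We verify (O). Suppose $K=\bigcup B_n$ as in (O), with $d\in B_0$. The ladder conditions pass to $B_0$, because they are universal or are witnessed by the coordinates. Suppose $\theta(b)$ fails in $G(B_0)$. Choose a map violating a test there.

Since $G(K)$ satisfies $\mathsf T$ and $\theta(b)$, the elements and witnesses required for a further step of the ladder exist in $G(K)$. They lie in some $G(B_n)$. Give this group the decomposition refined by that of $B_n$. We have lengthened the ladder. If $\theta(b)$ fails in the new top group, repeat. The bound on lengths forces this process to stop, at a longer ladder whose top group satisfies $\theta(b)$. This contradicts maximality, so (O) holds.

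Apply Theorem 6.3 to each factor in turn. It replaces $K_0$ by some $A*F_k$ and every other factor by a free group. So $\theta$ has a solution in some $A*F_{k'}$. By Lemma 4.1(c), it has one in $A$. ∎

**Corollary 8.2.** *A closed subgroup of a model of $\mathsf T$ is elementary.*

*Proof.* We may assume that $A\le M$ are countable. Proposition 8.1 and compactness give a countable $A_1\succ A$ with $M\prec_2A_1$. By Proposition 3.2, $M$ is closed in $A_1$. Iterating gives
$$A\le M\le A_1\le M_1\le A_2\le\cdots,$$
where $A\prec A_1\prec\cdots$ and $M\prec M_1\prec\cdots$. Both chains have the same union, so $A\prec M$. ∎

**Proof of Theorem A.** The group $F$ satisfies $\mathsf T$, which gives necessity. If $G\models\mathsf T$, then $G*F\models\mathsf T$ by Lemma 3.3. Both factors are closed in it. Hence $G\prec G*F\succ F$. ∎

**Proof of Theorem B.** The equivalences follow from Proposition 3.2 and Corollary 8.2. Corollary 6.4, applied to the groups $G*F_k$, gives the towers.

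Conversely, suppose the towers exist and $G$ contains no $\mathbb Z^2$. By (F3), $A\prec_1G*F_\omega$. The towers have no abelian floors, so they do not enlarge centralizers of elements of $A$. Thus $A\models\mathsf T$. By Lemma 4.1, applied after passing to countable elementary substructures, $A\prec_2U$ for each of these towers $U$. Therefore $A\prec_2G*F_\omega$, and so $A\prec_2G$. ∎

**Proof of Theorem C.** In a model of $\mathsf T_0$ without $\mathbb Z^2$, centralizers of non-trivial elements embed in $\mathbb Q$. Such a centralizer is $p$-divisible exactly when it contains a copy of $\mathbb Z[1/p]$. Theorem A therefore gives sufficiency, and the necessity of excluding $\mathbb Z[1/p]$.

Now let $G$ be elementarily free and contain no $\mathbb Z^2$. Apply Corollary 6.4 to $F\le F*G$. Each finite subset of $G$, enlarged to contain a non-commuting pair, lies in a tower $U\le F*G*F_\omega$ over $F$. This tower has no abelian floors, so it satisfies $\mathsf T$. By Kurosh's theorem, $U\cap G$ is a non-abelian free factor of $U$. It is finitely generated and satisfies $\mathsf T$, so it is elementarily free. ∎

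## References

[BF] M. Bestvina, M. Feighn, *Notes on Sela's work: limit groups and Makanin–Razborov diagrams*, LMS Lecture Note Ser. 358 (2009).

[Bo] O. Bogopolski, *A question about the elementary equivalence and acylindricity*, seminar note, Düsseldorf, 2020.

[DS] J. Dyer, G. P. Scott, *Periodic automorphisms of free groups*, Comm. Algebra 3 (1975).

[Gu] V. Guirardel, *Actions of finitely generated groups on ℝ-trees*, Ann. Inst. Fourier 58 (2008).

[GL] V. Guirardel, G. Levitt, *JSJ decompositions of groups*, Astérisque 395 (2017).

[GLS] V. Guirardel, G. Levitt, R. Sklinos, *Towers and the first-order theories of hyperbolic groups*, Mem. Amer. Math. Soc.; arXiv:2007.14148.

[JS] E. Jaligot, Z. Sela, *Makanin–Razborov diagrams over free products*, Illinois J. Math. 54 (2010).

[KM] O. Kharlampovich, A. Myasnikov, *Elementary theory of free non-abelian groups*, J. Algebra 302 (2006).

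[KMS] O. Kharlampovich, A. Myasnikov, R. Sklinos, *Fraïssé limits of limit groups*, J. Algebra 545 (2020).

[KN1] O. Kharlampovich, C. Natoli, *Non-∀-homogeneity in free groups*, Bull. Math. Sci. 11 (2021).

[KN2] O. Kharlampovich, C. Natoli, *On countable elementary free groups*, arXiv:2006.02414.

[MN] A. Miasnikov, A. Nikolaev, *Nonstandard free groups*, arXiv:2602.02933.

[Pe] C. Perin, *Elementary embeddings in torsion-free hyperbolic groups*, Ann. Sci. Éc. Norm. Supér. 44 (2011), and its erratum.

[RS] E. Rips, Z. Sela, *Structure and rigidity in hyperbolic groups I*, Geom. Funct. Anal. 4 (1994).

[Sc] G. P. Scott, *Finitely generated 3-manifold groups are finitely presented*, J. London Math. Soc. 6 (1973).

[S1] Z. Sela, *Diophantine geometry over groups I*, Publ. Math. IHÉS 93 (2001).

[S3] Z. Sela, *Diophantine geometry over groups III*, Israel J. Math. 147 (2005).

[S6] Z. Sela, *Diophantine geometry over groups VI*, Geom. Funct. Anal. 16 (2006).

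[Sk] R. Sklinos, *The free group does not have the finite cover property*, Israel J. Math. 227 (2018).
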